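\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage]{hyperref}

\newtheorem{df}{Definition}[section]
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\newtheorem{cor}[df]{Corollary}
\newtheorem{rem}[df]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\MinArea}{\mathrm{MinArea}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\eps}{\varepsilon}

\title{Areas and lengths of minimal surfaces for Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every Hitchin representation $\rho:\pi_1(S)\to PSL(n,\R)$ admits an equivariant minimal surface in the symmetric space. Labourie conjectured that it is unique, and Sagman and Smillie disproved this for $n\geq4$. In this paper, we prove three estimates on the whole Hitchin component, with constants independent of the representation and of the genus. First, each sublevel set $\{E_\rho\leq A\}$ of the energy on Teichm\"uller space contracts to a point inside $\{E_\rho\leq60nA\}$. So the Morse theoretic content of Labourie's conjecture survives up to a constant factor. Secondly, up to a factor of order $n$, the minimal area is the self-intersection number of the geodesic current of $\rho$, and the energy is its extremal length. Finally, every equivariant minimal surface, stable or not, has distortion at most $\pi\sqrt{2n}$ along almost every geodesic.
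\end{abstract}
\maketitle

\section{Introduction}
Let $S$ be a closed oriented surface of genus at least $2$, with fundamental group $\Gamma$ and Teichm\"uller space $\T$. The Hitchin component $\Hit_n$ consists of the conjugacy classes of representations $\Gamma\to PSL(n,\R)$ which deform to the composition of a Fuchsian representation with the irreducible representation of $PSL(2,\R)$ \cite{Hitchin92}. We assume $n\geq3$ throughout. Let $X=SL(n,\R)/SO(n)$, scaled so that $\mathrm{diag}(e^{a_1},\dots,e^{a_n})$ has translation length $(\sum a_k^2)^{1/2}$.

For $\rho\in\Hit_n$ and $\Sigma\in\T$, there is a unique $\rho$-equivariant harmonic map $f:\tilde\Sigma\to X$ \cite{Corlette}. Its energy defines a function $E_\rho$ on $\T$. The critical points of $E_\rho$ correspond to the equivariant minimal surfaces, and the critical values are their areas. Labourie \cite{LabourieEnergy} proved that $E_\rho$ is proper, so it attains its minimum $\MinArea(\rho)$.

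Labourie conjectured that there is no other critical point. This holds for the split groups of rank $2$ \cite{Loftin,LabourieCyclic}. After Markovi\'c \cite{Markovic} found a counterexample for a product of three surfaces, Sagman and Smillie \cite{SS} disproved the conjecture for $n\geq4$ and genus at least $3$. In this range, Deb, Dhochak, Kumar and Prasad \cite{DDKP} found open sets of representations with at least three nondegenerate minimal surfaces. These results do not say how far $E_\rho$ can be from having a single critical point.

Dai and Li \cite{DaiLi} proposed to study a representation through the pullback metrics of its minimal surfaces. For two families of Higgs bundles, they proved that this metric is negatively curved and dominates the Fuchsian metric. Li \cite{Li} extended the domination to all Hitchin representations. On the other hand, the pullback metric a priori only bounds the lengths of $\rho$ from above, since the surface might be badly distorted in $X$.

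Our aim is to control both the failure of uniqueness and the distortion, for all Hitchin representations at once. No constant in the theorems below depends on $\rho$, on $\Sigma$ or on the genus.
\\

$\bullet$ \textbf{Labourie's Conjecture up to a Constant.} If $E_\rho$ has only one critical point, then its gradient flow contracts $\T$ to that point without increasing the energy. We show that there is always a contraction which increases the energy by at most a fixed factor.

\begin{thm}\label{contract1}
There is a continuous, mapping class group equivariant map
\[
H:\Hit_n\times\T\times[0,1]\to\T
\]
such that $H(\rho,\Sigma,0)=\Sigma$, the point $\Sigma_\rho=H(\rho,\Sigma,1)$ does not depend on $\Sigma$, and
\[
E_\rho(H(\rho,\Sigma,t))\leq60\,n\,E_\rho(\Sigma),\qquad E_\rho(\Sigma_\rho)\leq30\,n\,\MinArea(\rho).
\]
In particular, every nonempty sublevel set $\{E_\rho\leq A\}$ is contractible inside $\{E_\rho\leq60nA\}$.
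\end{thm}

So every reduced homology class present at the level $A$ has died by the level $60nA$. For minimal surfaces this means the following.

\begin{cor}\label{morse}
Let $\rho\in\Hit_n$ and $A\geq\MinArea(\rho)$.\\
(1) Any two minimal surfaces of area at most $A$ are joined by a path of equivariant harmonic maps of area at most $60nA$.\\
(2) If they are distinct strict local minima of $E_\rho$, there is a third minimal surface, whose area is larger than both and at most $60nA$.\\
(3) If no minimal surface has area in $[A,60nA]$, then $\{E_\rho\leq A\}$ is contractible. If moreover the minimal surfaces of area less than $A$ are nondegenerate, the sum of $(-1)^{\mathrm{index}}$ over them is $1$.
\end{cor}

\begin{rem}
For $n\geq4$ and genus at least $3$, neither factor in Theorem \ref{contract1} can be replaced by $1$, because no minimal surface can be chosen continuously in $\rho$ \cite{SS}. The theorem is also not a consequence of properness. In Proposition \ref{example} we give representations of fixed genus and rank, with proper energy, for which it fails with any given constant.
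\end{rem}

The closest earlier results concern lengths and energies for hyperbolic surfaces. Lenzhen and Rafi \cite{LR} proved that hyperbolic and extremal lengths are quasi-convex along Teichm\"uller geodesics, with a constant depending on the topology. Kim, Wan and Zhang \cite{KWZ} deduced quasi-convexity of certain energy functions with hyperbolic surfaces as targets. Our paths are not built from this property, and they depend on $\rho$.
\\

$\bullet$ \textbf{Area vs Length Spectrum.} Let $\lambda_1(\gamma)\geq\dots\geq\lambda_n(\gamma)$ be the moduli of the eigenvalues of $\rho(\gamma)$. By the work of Labourie \cite{LabourieCross} and Martone and Zhang \cite{MZ}, there is a geodesic current $\mu_\rho$ with
\[
i(\mu_\rho,\gamma)=\log\frac{\lambda_1(\gamma)}{\lambda_n(\gamma)},\qquad\gamma\in\Gamma.
\]
Up to normalization, $i(\mu_\rho,\mu_\rho)$ is the Liouville volume of Bridgeman, Canary, Labourie and Sambarino \cite{BCLS}. The extremal length of a current $\mu$ on $\Sigma$ (compare \cite{MGT1}) is
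\[
\EL_\Sigma(\mu)=\sup_g\frac{\ell_g(\mu)^2}{\Area(g)},
\]
where $g$ runs over the smooth conformal metrics on $\Sigma$ and $\ell_g$ is the length. Neither quantity involves a harmonic map.

\begin{thm}\label{area1}
For every $\rho\in\Hit_n$ and every $\Sigma\in\T$,
\begin{align}
\frac1\pi\,i(\mu_\rho,\mu_\rho)&\leq\MinArea(\rho)\leq10\,n\,i(\mu_\rho,\mu_\rho),\label{areaineq}\\
\frac1{\pi^2}\,\EL_\Sigma(\mu_\rho)&\leq E_\rho(\Sigma)\leq4\,n\,\EL_\Sigma(\mu_\rho).\label{energyineq}
\end{align}
\end{thm}

The lower bounds follow from a standard argument with intersection numbers, as in Croke and Dairbekov \cite{CD}. The content is in the upper bounds. Inequality \eqref{energyineq} is a higher rank counterpart of a theorem of Minsky \cite{Minsky}, who computed the energy between hyperbolic surfaces from lengths and extremal lengths, with an additive error depending on the genus.

\begin{rem}
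For a Fuchsian point of $\Hit_n$, we have $i(\mu_\rho,\mu_\rho)=\pi^2(n-1)^2|\chi(S)|$ and $\MinArea(\rho)=\frac\pi6(n^3-n)|\chi(S)|$. So in \eqref{areaineq} the lower bound is attained for $n=3$, and the linear growth in $n$ of the upper bound is necessary.
\end{rem}

$\bullet$ \textbf{Distortion of the Pullback Metric.} Let $\sigma_f$ be the $(1,1)$ part of the pullback metric of the harmonic map $f$. For a minimal surface it is the pullback metric itself.

\begin{thm}\label{distortion1}
Let $\rho\in\Hit_n$, $\Sigma\in\T$ and let $f$ be the harmonic map. For Liouville almost every unit speed geodesic $c$ of $\sigma_f$,
\[
\lim_{T\to\infty}\frac{d_X(f(c(0)),f(c(T)))}{T}\geq\frac{1}{\pi\sqrt{2n}}.
\]
\end{thm}

For a minimal surface the limit is at most $1$. Hence the intrinsic and extrinsic distances are comparable along almost every geodesic. This holds for all differentials $(0,q_3,\dots,q_n)$, and in particular for the unstable surfaces of \cite{SS}.

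\begin{rem}
We do not bound the Teichm\"uller distance between two minimal surfaces, or the area of an arbitrary one. We do not know whether the constants in Theorems \ref{contract1} and \ref{distortion1} must depend on $n$. We also do not settle the Negative Curvature Conjecture of \cite{DaiLi}. Our proofs only need the curvature of $\sigma_f$ to be nonpositive and negative almost everywhere.
\end{rem}

The proofs rest on two constructions. From any Finsler norm on $S$ whose lengths dominate those of $\rho$, we build an equivariant Lipschitz map to $X$. The first variation of the energy towards this map bounds $E_\rho(\Sigma)$ by the integral of the norm. We then produce efficient dominating norms by laying out $\mu_\rho$ along the geodesics of $\sigma_f$. Since $\sigma_f$ is nonpositively curved, the resulting norm has area controlled by $i(\mu_\rho,\mu_\rho)$, however large $E_\rho(\Sigma)$ is.
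\\

\textbf{Structure of the article.} Section \ref{pre} collects the facts we use about harmonic maps and geodesic currents. In Section \ref{norms}, we bound the energy by dominating norms. In Section \ref{distortion}, we construct such norms from $\mu_\rho$, and prove Theorem \ref{distortion1} and \eqref{energyineq}. In Section \ref{contraction}, we prove Theorem \ref{contract1}, Corollary \ref{morse} and \eqref{areaineq}, and give the example outside the Hitchin component.

\section{Preliminaries and notations}\label{pre}
In this section, we state the known results used later and derive the easy inequalities.

\textbf{The symmetric space.} We view $X$ as the space of positive definite quadratic forms on $\R^n$ up to scale, with the action $h\cdot Q=Q\circ h^{-1}$. If $t_1,\dots,t_n$ are the eigenvalues of $Q'$ with respect to $Q$, then
\begin{equation}\label{dist}
d_X([Q],[Q'])=\frac12\min_{a\in\R}\Big(\sum_k(\log t_k-a)^2\Big)^{1/2}.
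\end{equation}
Put $\ell_\rho(\gamma)=\log(\lambda_1(\gamma)/\lambda_n(\gamma))$. The translation length of $\rho(\gamma)$ is $(\sum\log^2\lambda_k(\gamma))^{1/2}$, so
\begin{equation}\label{lengths}
\log\lambda_1(\gamma)\leq\ell_\rho(\gamma)\leq\sqrt2\,d_X(x,\rho(\gamma)x),\qquad x\in X.
\end{equation}

\textbf{Harmonic maps.} A Hitchin representation lifts to $SL(n,\R)$ and is irreducible over $\mathbb C$ \cite{Hitchin92}. Let $g_0$ be the conformal metric of curvature $-1$ on $\Sigma$. The harmonic map $f$ minimizes the energy $\frac12\int_S|du|^2dA$ among equivariant Lipschitz maps $u$. It is real analytic, and together with its derivatives it depends continuously on $(\rho,\Sigma)$, and smoothly on $\Sigma$ \cite{Slegers}. We have $\sigma_f=\frac12|df|^2_{g_0}\,g_0$, so
\begin{equation}\label{lip}
\Area(\sigma_f)=E_\rho(\Sigma),\qquad|df(v)|\leq\sqrt2\,|v|_{\sigma_f}.
\end{equation}
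If $f$ is minimal, then $|df(v)|=|v|_{\sigma_f}$. In our normalization, the metric domination theorem reads as follows.

\begin{thm}[Li \cite{Li}]\label{domination}
For every $\rho\in\Hit_n$ and every $\Sigma\in\T$, we have $\sigma_f\geq\frac{n^3-n}{12}\,g_0$.
\end{thm}

Write the Higgs field locally as $\phi\,dz$. Then $\sigma_f$ is a constant multiple of $|\phi|^2|dz|^2$, and the Hitchin equation gives the Bochner inequality
\[
\partial_z\partial_{\bar z}\log|\phi|^2\geq\frac{|[\phi,\phi^*]|^2}{|\phi|^2}\geq0.
\]
So $\sigma_f$ has curvature $K\leq0$. The function $K$ is real analytic, and it is not identically zero by Gauss--Bonnet. Hence $\sigma_f$ belongs to the class
\[
\mathcal N=\{\text{smooth metrics on $S$ with $K\leq0$ everywhere and $K<0$ almost everywhere}\}.
\]

\textbf{Geodesic currents.} Let $\G$ be the space of unordered pairs of distinct points of $\partial\Gamma$. A metric $\sigma\in\mathcal N$ has no flat strips, so each $\tau\in\G$ is the pair of endpoints of a unique $\sigma$-geodesic in $\tilde S$, which we also call $\tau$. By the Morse lemma it depends continuously on $(\sigma,\tau)$. Two distinct geodesics meet if and only if their endpoints are linked, and then we say that they cross.

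A geodesic current is a $\Gamma$-invariant Radon measure on $\G$. The intersection number $i(\mu,\nu)$ is the $\mu\times\nu$ measure of the set of crossing pairs modulo $\Gamma$. It is symmetric, bilinear and continuous, and weighted closed curves are dense in the space of currents \cite{Bonahon}.

Every Riemannian metric $g$ on $S$ has a current $\Li_g$ such that $i(\Li_g,\gamma)$ is the least length in the free homotopy class of $\gamma$ \cite{MGT2}. We put $\ell_g(\nu)=i(\Li_g,\nu)$. For $\sigma\in\mathcal N$, the current $\Li_\sigma$ is the classical Liouville current \cite{CFF}. Fix a bounded Borel fundamental domain $D\subset\tilde S$. The formulas of Crofton and Santal\'o give, for every current $\nu$ and every $T>0$,
\begin{equation}\label{crofton}
\ell_\sigma(\nu)=\int_\G\mathrm{length}_\sigma(\tau\cap D)\,d\nu(\tau)
=\frac{\pi\Area(\sigma)}{2T}\int_{T^1S}\nu\{\tau\text{ crossing }c_v([0,T])\}\,dv.
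\end{equation}
Here $dv$ is the Liouville probability measure and $c_v$ is a lift of the geodesic tangent to $v$. In particular, $i(\Li_\sigma,\Li_\sigma)=\frac\pi2\Area(\sigma)$.

\begin{thm}[Labourie \cite{LabourieCross}, Martone--Zhang \cite{MZ}]\label{current}
For $\rho\in\Hit_n$, there is a unique current $\mu_\rho$ with $i(\mu_\rho,\gamma)=\ell_\rho(\gamma)$ for all $\gamma$. It has full support and no atoms.
\end{thm}

The measure of a box is the logarithm of a cross ratio of the limit curve, which is continuous and strictly monotone. This gives the last sentence of the theorem. The limit curve varies continuously with $\rho$ \cite{GW}, and hence so does $\mu_\rho$.

\begin{lem}\label{easy}
Let $\sigma=\sigma_f$. Then $i(\mu_\rho,\nu)\leq2\,i(\Li_\sigma,\nu)$ for every current $\nu$, and
\[
\ell_\sigma(\mu_\rho)\leq\pi E_\rho(\Sigma),\qquad i(\mu_\rho,\mu_\rho)\leq\pi\MinArea(\rho).
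\]
\end{lem}
\textit{Proof of Lemma \ref{easy}.}
The first inequality holds for closed curves by \eqref{lengths} and \eqref{lip}, and so for all currents by density. The choice $\nu=\Li_\sigma$ gives the second. If $f$ is minimal, the factor $2$ improves to $\sqrt2$. Using this twice for a least area surface, we get $i(\mu_\rho,\mu_\rho)\leq2\,i(\Li_\sigma,\Li_\sigma)=\pi\MinArea(\rho)$.
\qed\\

We use the following notations in the rest of the paper.\\
(1) A \emph{norm} on $S$ is a continuous function $N:TS\to\R$ which is a norm on each tangent plane. Its path metric on $\tilde S$ is $d_N$. The path metric of $g_0$ is $d_0$.\\
(2) $\|N\|_\sigma$ is the function on $S$ whose value at $p$ is the root mean square of $N$ over the $\sigma$-unit circle of $T_pS$. For a map $u$ to $X$, $\|du\|_\sigma$ is the same quantity for $v\mapsto|du(v)|$. Thus $u$ has energy $\int_S\|du\|_\sigma^2\,dA_\sigma$, and $\|df\|_{\sigma_f}=1$.\\
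(3) $[m]\in\T$ is the conformal class of a continuous Riemannian metric $m$. By the measurable Riemann mapping theorem, it is well defined and continuous under uniform convergence of $m$.

\section{Bounding the energy by dominating norms}\label{norms}
In this section, we turn an upper bound for the length spectrum into an upper bound for the energy.

\begin{df}
A norm $N$ dominates $\rho$ if every piecewise smooth closed curve in the free homotopy class of $\gamma$ has $N$-length at least $\ell_\rho(\gamma)$, for all $\gamma\in\Gamma$.
\end{df}

The dominating norms form a convex set. It contains $2|\cdot|_{\sigma_f}$ by \eqref{lengths} and \eqref{lip}.

\begin{thm}\label{key}
Let $\rho\in\Hit_n$, $\Sigma\in\T$ and $\sigma=\sigma_f$. If $N$ dominates $\rho$, then
\[
E_\rho(\Sigma)\leq\frac{13}5\sqrt n\int_S\|N\|_\sigma\,dA_\sigma.
\]
\end{thm}

\begin{rem}
It is essential that the right hand side is linear in $N$. The norms of Section \ref{distortion} may concentrate on a set of small area, and we have no control of the integral of their square.
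\end{rem}

We first record a consequence.

\begin{cor}\label{riem}
If a continuous Riemannian metric $m$ dominates $\rho\in\Hit_n$, then
\[
E_\rho([m])\leq7\,n\,\Area(m).
\]
\end{cor}
\textit{Proof of Corollary \ref{riem}.}
We can approximate $m$ uniformly by larger smooth metrics, so we may assume that $m$ is smooth. Take $\Sigma=[m]$ and write $m=\varphi^2\sigma_f$ with $\varphi>0$. By Theorem \ref{key} and Cauchy--Schwarz,
\[
E_\rho(\Sigma)\leq\frac{13}5\sqrt n\int_S\varphi\,dA_{\sigma_f}\leq\frac{13}5\sqrt{n\,\Area(m)\,E_\rho(\Sigma)}.
\]
Since $(13/5)^2<7$, the corollary follows.
\qed\\

\textit{Proof of Theorem \ref{key}.}
We compare $f$ with the map given by the following lemma, which is proved below.

\begin{lem}\label{map}
If $N$ dominates $\rho$ and $s>1$, there is a $\rho$-equivariant map $u:\tilde S\to X$ with
\[
d_X(u(p),u(p'))\leq\sqrt n\,\Big(d_N(p,p')+\frac s2\,d_0(p,p')\Big),\qquad p,p'\in\tilde S.
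\]
\end{lem}

Put $M=\sqrt n\,(N+\frac s2|\cdot|_{g_0})$. For $t\in[0,1]$, let $u_t(p)$ be the point at the fraction $t$ of the geodesic from $f(p)$ to $u(p)$. The map $u_t$ is equivariant. By convexity of the distance in $X$,
\[
d_X(u_t(p),u_t(p'))\leq(1-t)\,d_X(f(p),f(p'))+t\,d_X(u(p),u(p')).
\]
So $u_t$ is Lipschitz, and $|du_t(v)|\leq(1-t)|df(v)|+tM(v)$ wherever it is differentiable. Minkowski's inequality gives $\|du_t\|_\sigma\leq1-t+t\|M\|_\sigma$ almost everywhere. Since $f$ minimizes the energy,
\[
E_\rho(\Sigma)\leq\int_S\big(1-t+t\|M\|_\sigma\big)^2\,dA_\sigma.
\]
Equality holds at $t=0$, so the derivative of the right hand side at $0$ is nonnegative. That is,
\[
E_\rho(\Sigma)\leq\int_S\|M\|_\sigma\,dA_\sigma.
\]
By Theorem \ref{domination},
\[
\frac{\sqrt n}2\,|v|_{g_0}\leq\sqrt{\frac3{n^2-1}}\;|v|_\sigma\leq\sqrt{\frac38}\;|v|_\sigma.
\]
Hence $\|M\|_\sigma\leq\sqrt n\,\|N\|_\sigma+s\sqrt{3/8}$. Letting $s\to1$, we obtain
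\[
\Big(1-\sqrt{\tfrac38}\Big)E_\rho(\Sigma)\leq\sqrt n\int_S\|N\|_\sigma\,dA_\sigma.
\]
Finally, $1-\sqrt{3/8}>5/13$.
\qed\\

\textit{Proof of Lemma \ref{map}.}
The construction is a Poincar\'e series version of the adapted norms of Rota and Strang \cite{RS}. Fix $o\in\tilde S$ and a lift of $\rho$ to $SL(n,\R)$.

Step 1: We pass from eigenvalues to operator norms. By Burnside's theorem, there is a finite set $F\subset\Gamma$ such that $\rho(F)$ spans the $n\times n$ matrices. So $B\mapsto\max_{\eta\in F}|\mathrm{tr}(B\rho(\eta))|$ is a norm on matrices. Since $N$ dominates $\rho$, \eqref{lengths} gives $\log\lambda_1(\gamma)\leq d_N(o,\gamma o)$. Therefore
\[
\|\rho(\gamma)\|\leq C_1\max_{\eta\in F}\lambda_1(\gamma\eta)\leq C_2\,e^{d_N(o,\gamma o)},
\]
with $C_1,C_2$ independent of $\gamma$. As $d_N$ is symmetric, the same bound holds for $\|\rho(\gamma)^{-1}\|$.

Step 2: For $p\in\tilde S$ and $w\in\R^n$, define
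\[
Q_p(w)=\sum_{\gamma\in\Gamma}e^{-2d_N(p,\gamma o)-s\,d_0(p,\gamma o)}\,|\rho(\gamma)^{-1}w|^2.
\]
By Step 1, the series is bounded by a multiple of $\sum_\gamma e^{-s\,d_0(o,\gamma o)}$, which converges for $s>1$. The constant $C_2$ is used only for this convergence. So $Q_p$ is a positive definite quadratic form. Reindexing the sum gives $Q_{\beta p}=Q_p\circ\rho(\beta)^{-1}$ for $\beta\in\Gamma$, so $u(p)=[Q_p]$ is equivariant.

Let $\delta=2d_N(p,p')+s\,d_0(p,p')$. The triangle inequality, applied to each term, gives $e^{-\delta}Q_p\leq Q_{p'}\leq e^\delta Q_p$. By \eqref{dist}, $d_X(u(p),u(p'))\leq\frac12\sqrt n\,\delta$.
\qed

\section{Distortion of pullback metric}\label{distortion}
In this section, we show that $\mu_\rho$ is long in the metric $\sigma_f$. More precisely, we prove the following, which contains Theorem \ref{distortion1} and \eqref{energyineq}.

\begin{thm}\label{distortion2}
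Let $\rho\in\Hit_n$, $\Sigma\in\T$ and $\sigma=\sigma_f$.\\
(1) $E_\rho(\Sigma)\leq2\sqrt n\,\ell_\sigma(\mu_\rho)$.\\
(2) $\pi^{-2}\,\EL_\Sigma(\mu_\rho)\leq E_\rho(\Sigma)\leq4n\,\EL_\Sigma(\mu_\rho)$.\\
(3) For almost every $v\in T^1S$, the limit of $\frac1Td_X(f(c_v(0)),f(c_v(T)))$ as $T\to\infty$ exists and is at least $1/(\pi\sqrt{2n})$.
\end{thm}

We first construct the norms. Let $\sigma\in\mathcal N$ and $\mu=\mu_\rho$. For $\tau\in\G$, let $r_\tau:\tilde S\to\R$ be the signed $\sigma$-distance to the geodesic $\tau$. The choice of sign plays no role. The normal exponential map of $\tau$ is a diffeomorphism. So $r_\tau$ is smooth, $|dr_\tau|_\sigma=1$, its level curves are connected, and its gradient lines are the geodesics perpendicular to $\tau$.

Fix a smooth even function $\psi$ with integral $1$, positive on $(-1,1)$ and zero elsewhere. For $\eps>0$, put
\[
\alpha_\tau=\frac1\eps\,\psi\Big(\frac{r_\tau}\eps\Big)\,dr_\tau,\qquad
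N_\eps(v)=\int_\G|\alpha_\tau(v)|\,d\mu(\tau),\qquad
V_\eps=\int_D\int_\G|\alpha_\tau|_\sigma\,d\mu(\tau)\,dA_\sigma.
\]
Over a compact subset of $\tilde S$, only a compact set of geodesics contributes. Hence $N_\eps(v)$ is finite and continuous in $(\rho,\sigma,\eps,v)$. It is $\Gamma$-invariant, and it is positive for $v\neq0$ because $\mu$ has full support. So $N_\eps$ is a norm on $S$.

\begin{lem}\label{smoothing}
The norm $N_\eps$ dominates $\rho$. If $\sigma$ has curvature at least $-\kappa^2$, then
\[
V_\eps\leq\cosh(\kappa\eps)\,\ell_\sigma(\mu).
\]
\end{lem}
\textit{Proof of Lemma \ref{smoothing}.}
Let $c$ be a closed curve in the class of $\gamma\neq1$, and let $\tilde c$ be a $\gamma$-invariant lift. Let $\mathcal F$ be a fundamental domain for $\langle\gamma\rangle$ on the set of geodesics crossing the axis of $\gamma$. Then $\mu(\mathcal F)=i(\mu,\gamma)=\ell_\rho(\gamma)$. For $\tau\in\mathcal F$, the function $r_\tau$ tends to $+\infty$ at one end of $\tilde c$ and to $-\infty$ at the other, so $\int_{\tilde c}|\alpha_\tau|\geq1$. Summing over the translates of $\mathcal F$, we get
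\[
\int_cN_\eps\geq\int_{\mathcal F}\Big(\int_{\tilde c}|\alpha_\tau|\Big)d\mu(\tau)\geq\ell_\rho(\gamma).
\]

Let $\pi_\tau$ be the nearest point projection to $\tau$. The sets $\{p\in D\}$ and $\{\pi_\tau(p)\in D\}$ are both fundamental domains for the action of $\Gamma$ on pairs $(p,\tau)$. So
\[
V_\eps=\int_\G\Big(\int_{\pi_\tau^{-1}(\tau\cap D)}|\alpha_\tau|_\sigma\,dA_\sigma\Big)d\mu(\tau).
\]
In Fermi coordinates $(r,t)$ along $\tau$, Jacobi field comparison gives $dA_\sigma\leq\cosh(\kappa r)\,dr\,dt$. The inner integral is therefore at most $\cosh(\kappa\eps)\,\mathrm{length}_\sigma(\tau\cap D)$. Now use \eqref{crofton}.
\qed\\

\textit{Proof of Theorem \ref{distortion2}.}
Write $E=E_\rho(\Sigma)=\Area(\sigma)$. The root mean square of a covector $\alpha$ over the unit circle is $|\alpha|_\sigma/\sqrt2$. By Minkowski's inequality, $\int_S\|N_\eps\|_\sigma\,dA_\sigma\leq V_\eps/\sqrt2$. Apply Theorem \ref{key} to $N_\eps$ and let $\eps\to0$. By Lemma \ref{smoothing},
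\[
E\leq\frac{13}{5\sqrt2}\sqrt n\,\ell_\sigma(\mu)\leq2\sqrt n\,\ell_\sigma(\mu).
\]
This is Part (1).

For Part (2), testing the extremal length on $\sigma$ gives $\EL_\Sigma(\mu)\geq\ell_\sigma(\mu)^2/E\geq E/(4n)$. Conversely, let $g=\varphi^2\sigma$ be a conformal metric, with $\varphi>0$. The inequality
\[
\ell_g(\nu)\leq\int_\G\Big(\int_{\tau\cap D}\varphi\,ds_\sigma\Big)d\nu(\tau)
\]
holds for a closed curve $\nu$, since the right hand side is then the $g$-length of its $\sigma$-geodesic. Both sides are continuous in $\nu$. For the right hand side, one sees this by replacing the indicator function of $D$ by a compactly supported continuous function whose translates sum to $1$. So the inequality holds for $\nu=\Li_\sigma$, where the right hand side equals $\frac\pi2\int_S\varphi\,dA_\sigma$. With Lemma \ref{easy},
\[
\ell_g(\mu)\leq2\,i(\Li_\sigma,\Li_g)\leq\pi\int_S\varphi\,dA_\sigma\leq\pi\sqrt{E\,\Area(g)}.
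\]
Hence $\EL_\Sigma(\mu)\leq\pi^2E$.

For Part (3), we use the standard fact that a segment can be closed up with bounded error, because $\Gamma$ is a nonelementary hyperbolic group acting cocompactly. Precisely, there is $R>0$ such that for all $p,p'\in\tilde S$, there are $\gamma\neq1$ and a point $x$ on the axis of $\gamma$ with $x\in B(p,R)$ and $\gamma x\in B(p',R)$. A geodesic which crosses $[p,p']$ either meets one of these two balls or crosses $[x,\gamma x]$. The geodesics meeting a ball of radius $R$ have uniformly bounded $\mu$-measure. So by \eqref{lengths} and \eqref{lip},
\[
\mu\{\tau\text{ crossing }[p,p']\}\leq\ell_\rho(\gamma)+C_1\leq\sqrt2\,d_X(f(p),f(p'))+C_2,
\]
with $C_1,C_2$ independent of $p,p'$. Take $p=c_v(0)$ and $p'=c_v(T)$, and integrate in $v$. By \eqref{crofton} and Part (1),
\[
\liminf_{T\to\infty}\int_{T^1S}\frac{d_X(f(c_v(0)),f(c_v(T)))}T\,dv\geq\frac{\sqrt2\,\ell_\sigma(\mu)}{\pi E}\geq\frac1{\pi\sqrt{2n}}.
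\]
By Pesin \cite{Pesin}, the geodesic flow of a closed nonpositively curved surface is ergodic on the set of vectors whose geodesic meets $\{K<0\}$. For $\sigma\in\mathcal N$ this set has full measure. By Kingman's subadditive ergodic theorem, the integrand converges almost everywhere to the limit of the integrals.
\qed

\section{Contraction of sublevel sets of the energy}\label{contraction}
In this section, we deform $\sigma_f$ to the norm $N_\eps$ while keeping control of the area. The main step is the following.

\begin{thm}\label{deform}
There is a continuous, mapping class group equivariant map $P:\Hit_n\times\T\times[0,1]\to\T$ with $P(\rho,\Sigma,0)=\Sigma$ and
\[
E_\rho(P(\rho,\Sigma,t))\leq60\,n\,E_\rho(\Sigma),\qquad
E_\rho(P(\rho,\Sigma,1))\leq\frac{30\,n}\pi\,i(\mu_\rho,\mu_\rho).
\]
\end{thm}

The second bound does not depend on $\Sigma$. We first deduce the remaining statements of the introduction.\\

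\textit{Proof of Theorems \ref{contract1} and \ref{area1}.}
Inequality \eqref{energyineq} is in Theorem \ref{distortion2}. Inequality \eqref{areaineq} follows from Lemma \ref{easy} and Theorem \ref{deform}, since $30/\pi<10$. The same two results give
\begin{equation}\label{end}
E_\rho(P(\rho,\Sigma',1))\leq30\,n\,\MinArea(\rho)\qquad\text{for all }\Sigma'\in\T.
\end{equation}

The current $\mu_\rho$ has full support, so it is filling. The hyperbolic length of a filling current has a unique minimum on $\T$, which depends continuously on the current (see \cite{HS}). Let $b(\rho)$ be this minimum for $\mu_\rho$. Let $\beta(\rho,\Sigma,\cdot):[0,1]\to\T$ be the Teichm\"uller geodesic from $\Sigma$ to $b(\rho)$. Define
\[
H(\rho,\Sigma,t)=
\begin{cases}
P(\rho,\Sigma,2t),&0\leq t\leq\frac12,\\
P(\rho,\beta(\rho,\Sigma,2t-1),1),&\frac12\leq t\leq1.
\end{cases}
\]
This map is continuous and equivariant, and it ends at $\Sigma_\rho=P(\rho,b(\rho),1)$. The energy bounds follow from Theorem \ref{deform} on the first half and from \eqref{end} on the second.
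\qed\\

\textit{Proof of Corollary \ref{morse}.}
For Part (1), join both conformal structures to $\Sigma_\rho$ by $H$, and recall that the area of a map is at most its energy. Part (2) is the mountain pass theorem for the smooth proper function $E_\rho$, where Part (1) bounds the min-max value. In Part (3), the inclusion of $\{E_\rho\leq A\}$ in $\{E_\rho\leq60nA\}$ is a homotopy equivalence by Morse theory, and it is null-homotopic by Theorem \ref{contract1}. So $\{E_\rho\leq A\}$ is contractible, and the signed count is its Euler characteristic.
\qed\\

\textit{Proof of Theorem \ref{deform}.}
Keep the notations of Section \ref{distortion}, and put
\[
W_\eps=\int_\G\int_\G\Big(\int_D|\alpha_\tau\wedge\alpha_{\tau'}|\Big)d\mu(\tau)\,d\mu(\tau').
\]
Like $V_\eps$, this does not depend on $D$, and it is continuous in $(\rho,\sigma,\eps)$ for $\eps>0$. The sign of the curvature enters through the next lemma, whose proof we postpone.

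\begin{lem}\label{crossing}
If $(\rho_j,\sigma_j)\to(\rho,\sigma)$ in $\Hit_n\times\mathcal N$ and $\eps_j\to0$, then
\[
\limsup_{j\to\infty}W_{\eps_j}(\rho_j,\sigma_j)\leq i(\mu_\rho,\mu_\rho).
\]
\end{lem}

Step 1: We choose $\eps$. For $\eps>0$, let
\[
R(\rho,\sigma,\eps)=\max\Big\{1,\ \frac{V_\eps}{\ell_\sigma(\mu_\rho)},\ \frac{W_\eps}{i(\mu_\rho,\mu_\rho)}\Big\},
\]
and let $R(\rho,\sigma,0)=1$. By Lemmas \ref{smoothing} and \ref{crossing}, $R$ is continuous on $\Hit_n\times\mathcal N\times[0,\infty)$. Let $\eps(\rho,\sigma)>0$ be the solution of
\[
\eps+\max_{0\leq\eps'\leq\eps}R(\rho,\sigma,\eps')=\frac{15}{14}.
\]
The left hand side is continuous and strictly increasing in $\eps$. So the solution is unique, continuous in $(\rho,\sigma)$, and invariant under diffeomorphisms of $S$.

Now take $\sigma=\sigma_f$, $\eps=\eps(\rho,\sigma)$ and $E=E_\rho(\Sigma)$. By Lemma \ref{easy},
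\begin{equation}\label{VW}
V_\eps\leq\frac{15}{14}\,\pi E,\qquad W_\eps\leq\frac{15}{14}\,i(\mu,\mu)\leq\frac{15}{14}\,\pi E.
\end{equation}

Step 2: We define the deformation. The norm
\[
N^t=2(1-t)\,|\cdot|_\sigma+t\,N_\eps,\qquad0\leq t\leq1,
\]
is a convex combination of dominating norms, so it dominates $\rho$. Let $B_t(p)\subset T_p^*S$ be its dual unit ball, that is, the convex body with support function $N^t$. Let $\mathcal E_t(p)$ be the ellipse of least area containing $B_t(p)$. It is centered at the origin and depends continuously on $B_t(p)$. By John's theorem, $\mathcal E_t(p)\subset\sqrt2\,B_t(p)$.

Let $m_t$ be the continuous Riemannian metric with dual unit balls $\mathcal E_t(p)$. Then $|\cdot|_{m_t}\geq N^t$, so $m_t$ dominates $\rho$. Also $m_0=4\sigma$. Define
\[
P(\rho,\Sigma,t)=[m_t].
\]
Every step is continuous in $\rho$, in the complex structure and in $t$, and commutes with the orientation preserving diffeomorphisms of $S$. So $P$ is well defined, continuous and equivariant, and $P(\rho,\Sigma,0)=\Sigma$.

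Step 3: We estimate the area of $m_t$. The body $B_t(p)$ is the Minkowski sum of the disc of radius $2(1-t)$ and of $tZ$, where $Z$ is the Minkowski integral of the segments $[-\alpha_\tau,\alpha_\tau]$ with respect to $\mu$. Measured with $\sigma$, the perimeter and area of $Z$ are
\[
4\int_\G|\alpha_\tau|_\sigma\,d\mu(\tau),\qquad2\int_\G\int_\G|\alpha_\tau\wedge\alpha_{\tau'}|_\sigma\,d\mu(\tau)\,d\mu(\tau').
\]
These formulas are elementary for a finite sum of segments, and they pass to the limit. We have $dA_{m_t}=\frac1\pi|\mathcal E_t|\,dA_\sigma\leq\frac2\pi|B_t|\,dA_\sigma$. So Steiner's formula for $|B_t|$ gives
\[
\Area(m_t)\leq\frac2\pi\Big(4\pi(1-t)^2E+8t(1-t)V_\eps+2t^2W_\eps\Big).
\]
By \eqref{VW} and the identity $(1-t)^2+2t(1-t)+t^2=1$,
\[
\Area(m_t)\leq\frac{15}{14}\cdot8E,\qquad\Area(m_1)\leq\frac{15}{14}\cdot\frac4\pi\,i(\mu,\mu).
\]
Corollary \ref{riem} multiplies these bounds by $7n$, which gives the theorem.
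\qed\\

\textit{Proof of Lemma \ref{crossing}.}
Step 1: We show that for $\sigma\in\mathcal N$ and any $\eps>0$,
\begin{equation}\label{pair}
\int_{\tilde S}|\alpha_\tau\wedge\alpha_{\tau'}|\leq
\begin{cases}
1&\text{if $\tau$ and $\tau'$ cross},\\
2&\text{otherwise}.
\end{cases}
\end{equation}
We may assume $\tau\neq\tau'$. The form $dr_\tau\wedge dr_{\tau'}$ vanishes at $p$ exactly when $p$ lies on a complete geodesic perpendicular to both $\tau$ and $\tau'$. If $\tau$ and $\tau'$ cross, there is no such geodesic, since it would form with them a triangle with two right angles. If they are disjoint, there is at most one. Indeed, two would bound a quadrilateral with four right angles, which is flat by Gauss--Bonnet.

A geodesic perpendicular to $\tau$ meets each level curve of $r_\tau$ once. So on such a curve, $r_{\tau'}$ has no critical point in the first case and at most one in the second. By Rolle's theorem, the map $(r_\tau,r_{\tau'}):\tilde S\to\R^2$ is injective in the first case and at most two-to-one in the second. The form $\alpha_\tau\wedge\alpha_{\tau'}$ is the pullback under this map of a nonnegative form of integral $1$. So \eqref{pair} follows from the area formula.

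Step 2: We split $W_\eps$ according to whether $\tau$ and $\tau'$ cross. On triples $(p,\tau,\tau')$ with $\tau,\tau'$ crossing, we replace the fundamental domain $\{p\in D\}$ by $\{\tau\cap\tau'\in D\}$. By \eqref{pair}, these triples contribute at most $i(\mu,\mu)$. Let $Y_\eps$ be the set of non-crossing pairs $(\tau,\tau')$ which both pass within $\eps$ of a common point of $\overline D$. The other non-crossing pairs contribute nothing. Hence
\[
W_\eps\leq i(\mu,\mu)+2\,(\mu\times\mu)(Y_\eps).
\]

Step 3: Write $\mu_j=\mu_{\rho_j}$, and let $Y_j$ be the set $Y_{\eps_j}$ for the metric $\sigma_j$. Any sequence of pairs $(\tau_j,\tau_j')\in Y_j$ subconverges to a pair of $\sigma$-geodesics through a common point of $\overline D$. Crossing is an open condition on $\G\times\G$, so the two limits do not cross. Therefore they coincide.

So the sets $Y_j$ eventually lie in any given compact neighborhood $U$ of the compact set
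\[
\Delta=\{(\tau,\tau):\text{the $\sigma$-geodesic $\tau$ meets }\overline D\}.
\]
Since $\mu_j\to\mu_\rho$, we get $\limsup_j(\mu_j\times\mu_j)(Y_j)\leq(\mu_\rho\times\mu_\rho)(U)$. The current $\mu_\rho$ has no atoms, so $\Delta$ has measure zero and the right hand side can be made arbitrarily small. Finally, $i(\mu_j,\mu_j)\to i(\mu_\rho,\mu_\rho)$.
\qed\\

We end by showing that Theorem \ref{contract1} fails for general representations with proper energy.

\begin{prop}\label{example}
Let $S$ have genus $2$. For every $C\geq1$, there are a discrete, faithful, reductive representation $\rho:\Gamma\to SL(10,\R)$ with $E_\rho$ proper, and $A>0$, such that two points of $\{E_\rho\leq A\}$ cannot be joined inside $\{E_\rho\leq CA\}$.
\end{prop}
\textit{Proof of Proposition \ref{example}.}
Let $j:\Gamma\to SL(2,\R)$ be Fuchsian and let $\xi_1,\dots,\xi_4$ be a symplectic basis of $H^1(S,\mathbb Z)$. Put
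\[
\rho_t=j\oplus\bigoplus_{k=1}^4\mathrm{diag}(e^{t\xi_k},e^{-t\xi_k}).
\]
This representation preserves a totally geodesic $\mathbb H^2\times\R^4$. So $E_{\rho_t}=E_j+t^2h$, where $h(\Sigma)$ is the sum of the squared Hodge norms of the $\xi_k$. It is proper because $E_j$ is.

The Gram matrix of the $\xi_k$ is the positive definite symplectic matrix corresponding to the period matrix $\Omega(\Sigma)$, and $h$ is its trace. So $h$ is a proper function of $\Omega$ on the Siegel space. Fix $\Sigma_0\in\T$. Choose an integer $a$ such that $\mathrm{Re}\,\Omega_{12}<a$ wherever $h\leq2Ch(\Sigma_0)$.

In genus $2$, the period map is the universal covering of the complement, in the Siegel space, of the hypersurface of products of elliptic curves \cite{Mess}. This hypersurface contains $\{\Omega_{12}=a\}$. Take a loop in the complement, based at $\Omega(\Sigma_0)$, along which $\Omega_{12}-a$ winds once around $0$. Lift it to a path from $\Sigma_0$ to a point $\Sigma_1$. Then $h(\Sigma_1)=h(\Sigma_0)$.

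Since $\T$ is simply connected, $\Omega_{12}-a$ winds once along every path from $\Sigma_0$ to $\Sigma_1$. So every such path contains a point with $\mathrm{Re}\,\Omega_{12}>a$, and there $E_{\rho_t}>2Ct^2h(\Sigma_0)$. For large $t$, both $\Sigma_0$ and $\Sigma_1$ have energy at most $A=2t^2h(\Sigma_0)$.
\qed

\end{document}
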